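\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{nosep,label=\rm(\roman*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Universal and ADC lattices in large degree]{Universal and ADC quadratic lattices over totally real number fields of large degree}
\author{Claude}
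\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a totally real number field with a positive definite universal quadratic lattice of rank $m$ has degree at most $C(m)$ or root discriminant at most $C(m)$, where $C(m)$ depends only on $m$. The same holds for ADC lattices and for regular lattices of rank $m\ge 4$. The lattices need not be free or classical.

Consequently, the minimal rank of a universal lattice tends to infinity with the degree over real abelian fields, and more generally over totally real solvable fields of bounded derived length.
\end{abstract}
\maketitle

\section{Introduction}

A universal quadratic lattice is ADC in the sense of Clark, and an ADC lattice is regular \cite[Theorem 25]{Clark}. In \cite{He}, He classified the ADC lattices of rank at most three over local fields, and pointed out that from rank four on, ADC lattices and universal lattices coincide. He also raised the question of finiteness when the totally real base field is allowed to vary, and related it to Kitaoka's conjecture on ternary universal forms. Behind these questions lies a general one: which totally real fields carry a positive definite universal, ADC or regular lattice of a given rank?

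For ternary universal lattices, Kala and Yatsyna \cite{KY} proved finiteness in each degree. Kala, Kominers, Oller and Yatsyna \cite{KKOY} recently settled Kitaoka's conjecture, by showing that universal classical ternary forms exist only over $\Q(\sqrt2)$, $\Q(\sqrt3)$ and $\Q(\sqrt5)$. Real cyclotomic fields had been treated by Kr\'asensk\'y \cite{Kr}.

In arbitrary rank, the known results concern special families or most fields of a special type. Blomer and Kala \cite{BK} showed that the minimal rank of a classical universal form is unbounded over real quadratic fields. The rank is in fact large for almost all real quadratic fields \cite{KYZ}, and for almost all multiquadratic fields of a fixed degree \cite{Man}. Oller \cite{Oller} obtained lower bounds for primitive fields whose codifferent has a totally positive generator, and Yatsyna \cite{Yat}, extending \cite{Kala}, proved that the rank is unbounded in every degree greater than one. For regular lattices of rank at least four, the first non-existence results are due to Kala and Park \cite{KP} and concern real quadratic fields.

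In this paper, we prove a restriction that holds in every rank and for all fields of large degree, with no hypothesis on units, subfields, class numbers or zeros of $L$-functions. We first fix the terminology, which follows \cite{He,OM}.

\medskip
\noindent\textbf{General settings.}

Let $F$ be a totally real number field of degree $n$, with ring of integers $\OF$, embeddings $\sigma_1,\dots,\sigma_n$ into $\R$, discriminant $D_F$ and root discriminant $\rd(F)=D_F^{1/n}$. The absolute norm of a fractional ideal $\mathfrak a$ is written $N(\mathfrak a)$.

Let $M$ be an $\OF$-lattice of rank $m$ on a quadratic space $V$ with quadratic form $Q$ and bilinear form $B$, where $B(x,x)=Q(x)$. Its norm, scale and volume are denoted by $\fn(M)$, $\mathfrak s(M)$ and $\mathfrak v(M)$, so that $2\mathfrak s(M)\subseteq\fn(M)\subseteq\mathfrak s(M)$. All quadratic $\OF$-lattices below are positive definite at every $\sigma_i$ and satisfy $\fn(M)\subseteq\OF$.

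\begin{defn}
The lattice $M$ is called
\begin{enumerate}
\item \emph{universal} if it represents every totally positive $a\in\OF$;
\item \emph{ADC} if it represents every $a\in\OF$ represented by $V$;
\item \emph{regular} if it represents every $a\in\OF$ represented by its genus.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:universal}
For every $m\ge1$ there is a constant $C(m)$ with the following property. If $F$ admits a universal lattice of rank $m$, then
\[
[F:\Q]\le C(m)\quad\text{or}\quad \rd(F)\le C(m).
\]
\end{thm}

Thus the minimal rank of a universal lattice tends to infinity along every sequence of fields whose degrees and root discriminants tend to infinity. Universality can be weakened to regularity.

\begin{thm}\label{thm:regular}
Let $m\ge4$. The conclusion of Theorem \ref{thm:universal} also holds if $F$ admits a regular lattice of rank $m$, and in particular if it admits an ADC lattice of rank $m$.
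\end{thm}

\begin{cor}\label{cor:families}
Let $m\ge4$, and let $\mathcal F_m$ be the set of totally real number fields that admit a universal, ADC or regular lattice of rank $m$.
\begin{enumerate}
\item Fix a number field $F_0$ and an integer $\ell$. The fields in $\mathcal F_m$ that are Galois over $F_0$ with solvable group of derived length at most $\ell$ have bounded degree. In particular, the abelian fields in $\mathcal F_m$, including the multiquadratic ones, have bounded degree.
\item Only finitely many fields $\Q(\zeta_k+\zeta_k^{-1})$ belong to $\mathcal F_m$.
\end{enumerate}
\end{cor}

Both theorems are deduced from the following inequality.

\begin{thm}\label{thm:ideal}
For every $m\ge1$ there is a constant $C_0(m)$ with the following property. Suppose that $M$ has rank $m$ and represents all totally positive elements of $\fm\,\fn(M)$, where $\fm$ is a non-zero integral ideal. If $n\ge C_0(m)$, then
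\[
D_F\le\bigl(2^nN(\fm)\bigr)^{C_0(m)}.
\]
\end{thm}

\begin{re}
\begin{enumerate}
\item The first alternative in Theorem \ref{thm:universal} cannot be removed, since infinitely many real quadratic fields admit a universal form of rank $8$ \cite{Kim}.
\item We do not decide whether the second alternative can be removed. Our estimates lose factors exponential in $n$, so they give no information on families of bounded root discriminant, such as infinite class field towers.
\item The proof is by contradiction, and we do not compute the constants.
\end{enumerate}
\end{re}

The proof compares the number of integers of $F$ in a box with the number of vectors of $M$ in a product of balls. Universality bounds the first number by the second. Taking inner products with a basis bounds the second by the first. We perturb the logarithms of the side lengths at random, and work at the smallest volume at which some perturbed box contains many integers. At this volume both bounds are nearly tight. This forces randomly chosen short vectors of $M$ to lie very close to a subspace at almost every real place, which turns out to be incompatible with the integrality of Gram determinants.

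Bounding inner products of short vectors is a standard device in this subject; see \cite{BK,KY}. We regard our counting functions as dimensions of spaces of sections, following van der Geer and Schoof \cite{GS}, and the random perturbation plays the role of the generic twist of a vector bundle studied by Raynaud \cite{Ray}. The analytic tools are an inequality of Regev and Stephens-Davidowitz \cite{RS} and the Fourier method of Hal\'asz \cite{Hal}.

Section \ref{sec:boxes} contains the two comparison inequalities. In Section \ref{sec:gauss}, we bound the covering numbers of progressions generated by random vectors of $M$. In Section \ref{sec:prog}, we show that a progression with the smallest possible covering number lies near a subspace. The results stated above are proved in Section \ref{sec:proof}.

\section{Counting lattice points in boxes}\label{sec:boxes}

In this section, implied constants depend only on $m$. Put
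\[
\fn:=\fn(M),\qquad \nu:=N(\fn)^{1/n},\qquad g:=\tfrac12\log\rd(F),\qquad \kappa:=\tfrac1n\log N(\fm).
\]
For $v\in\R^n$, write $\bar v=\frac1n\sum_iv_i$ and $\|v\|=\frac1n\sum_i|v_i|$. Inequalities between vectors and positive parts $v_+$ are taken coordinatewise. A real number is identified with the corresponding constant vector, and $\be_1,\dots,\be_n$ is the standard basis.

For $\beta\in F$ and $x\in V$, define
\[
|\beta|_i:=|\sigma_i(\beta)|/\nu\quad\text{and}\quad |x|_i:=|Q(x)|_i^{1/2}.
\]
The latter extends to a Euclidean norm on $V\otimes_{\sigma_i}\R$, and $|B(x,y)|_i\le|x|_i|y|_i$. Every non-zero element $x$ of $\fn$ or of $M$ satisfies $\prod_i|x|_i\ge1$. For a subgroup $\Gamma$ of $\fn$ or of $M$, put
\[
\Gamma[v]:=\{x\in\Gamma\mid |x|_i\le e^{v_i}\text{ for all }i\},\qquad f_\Gamma(v):=\tfrac1n\log\#\Gamma[v].
\]
We abbreviate $h:=f_{\fn}$ and $f:=f_M$, and write $f_W:=f_{M\cap W}$ for an $F$-subspace $W$ of $V$.

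\begin{prop}\label{prop:upper}
Let $x_1,\dots,x_k\in M$ be a basis of $W$, let $x_1^*,\dots,x_k^*\in W$ be its Gram--Schmidt orthogonalization, and put $w_j:=(\log|x_j^*|_i)_i\in\R^n$.
\begin{enumerate}
\item We have $\sum_j\bar w_j\ge-k$.
\item For all $v$, we have $f_W(v)\le\sum_jh(v+w_j)+O(1)$.
\item If $\bar v\ge\bar w_j+2g+7$ for all $j$, then $f_W(v)\le k(\bar v-g)+O(1)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:lower}
Suppose that $M$ represents all totally positive elements of $\fm\fn$, and that $g\ge\max\{8,\kappa\}$. Then for all $v$,
\[
h(2v)\le f(v)+2(\bar v-g)_++O(\kappa+g^{2/3}\log g).
\]
\end{prop}

The proofs require two lemmas.

\begin{lem}\label{lem:basic}
Let $\Gamma$ be a subgroup of $M$ or of $\fn$, and put $d=m$ or $d=1$, respectively.
\begin{enumerate}
\item For $w\ge0$, any translate of the product of the balls of radii $e^{v_i+w_i}$ contains at most $5^{dn}e^{dn\bar w}\#\Gamma[v]$ points of $\Gamma$. Hence, for all $v,v'$,
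\[
f_\Gamma(v')\le f_\Gamma(v)+d\|(v'-v)_+\|+O(1).
\]
\item We have $0\le f_\Gamma(v)\le d(\bar v)_++O(1)$ and $h(v)\ge\bar v-g$.
\item If $\Gamma'\subseteq\Gamma$ has finite index, then $f_\Gamma\le f_{\Gamma'}+\frac1n\log[\Gamma:\Gamma']+O(1)$.
\item For subspaces $W,W'$ of $V$, we have $f_W+f_{W'}\le f+f_{W\cap W'}+O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Cover the $i$-th ball by at most $(5e^{w_i})^d$ balls of radius $e^{v_i}/2$. Two points of $\Gamma$ in the same product of small balls differ by an element of $\Gamma[v]$.

(ii) The upper bound follows from (i), because $\Gamma[v-\bar v-1]=\{0\}$. In the coordinates $\sigma_i/\nu$, the lattice $\fn$ has covolume $e^{ng}$. So some translate of $\prod_i[0,e^{v_i}]$ contains at least $e^{n(\bar v-g)}$ of its points, and their differences lie in $\fn[v]$.

(iii) Apply (i) to each coset of $\Gamma'$.

(iv) Addition maps $(M\cap W)[v]\times(M\cap W')[v]$ to $M[v+1]$, and each fibre has at most $\#(M\cap W\cap W')[v+1]$ elements. Now use (i).
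\end{proof}

\begin{lem}\label{lem:poisson}
Let $\mathfrak b$ be a fractional ideal, embedded in $\R^n$ by the $\sigma_i$. If $\prod_ib_i\ge1000^nD_FN(\mathfrak b)$, then every box $\prod_i[c_i-b_i,c_i+b_i]$ has a point of $\mathfrak b$ in its interior, and contains at most $2\cdot4^nD_F^{-1/2}N(\mathfrak b)^{-1}\prod_ib_i$ points of $\mathfrak b$.
\end{lem}
\begin{proof}
Apply Poisson summation to $\psi(x)=\prod_i(1-|x_i-c_i|/b_i)_+$. For $\gamma$ in the dual lattice, put $Y(\gamma)=\prod_i\max\{1,b_i|\sigma_i(\gamma)|\}$. Then $|\hat\psi(\gamma)|\le Y(\gamma)^{-2}\prod_ib_i$.

The dual lattice is an ideal of norm $(D_FN(\mathfrak b))^{-1}$, so $\prod_ib_i|\sigma_i(\gamma)|\ge1000^n$ for $\gamma\ne0$. Hence $Y(\gamma)\ge1000^n$ for $\gamma\ne0$, and every unit cube contains at most one point $(b_i\sigma_i(\gamma))_i$. A dyadic decomposition in each coordinate gives
\[
\sum_{\gamma\ne0}Y(\gamma)^{-2}\le1000^{-n/2}\sum_\gamma Y(\gamma)^{-3/2}\le\Bigl(1000^{-1/2}\sum_{l\ge0}2^{l+2}2^{-3l/2}\Bigr)^n<\frac12.
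\]
So $\sum_{\beta\in\mathfrak b}\psi(\beta)$ lies between $1/2$ and $3/2$ times $D_F^{-1/2}N(\mathfrak b)^{-1}\prod_ib_i$. This proves the first assertion. For the second, replace $b_i$ by $2b_i$. The new function $\psi$ is at least $2^{-n}$ on the original box.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $M_0=\sum_j\OF x_j$. We have $\mathfrak v(M\cap W)\subseteq(2^{-1}\fn)^k$, while $\mathfrak v(M_0)$ is generated by $\prod_jQ(x_j^*)$. Taking norms, we obtain
\begin{equation}\label{eq:index}
1\le[M\cap W:M_0]\le2^{kn/2}\exp\Bigl(n\sum_j\bar w_j\Bigr).
\end{equation}
This gives (i).

A vector $x\in(M\cap W)[v]$ is determined by the elements $\beta_j=2B(x,x_j)$ of $\fn$. The difference $\beta_j-2B(x,x_j^*)$ depends only on $\beta_1,\dots,\beta_{j-1}$, and $|2B(x,x_j^*)|_i\le2e^{v_i+w_{j,i}}$. By Lemma \ref{lem:basic}(i), there are at most $\exp(nh(v+w_j)+O(n))$ choices of $\beta_j$ once the earlier ones are fixed. This gives (ii).

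For (iii), let $x=\sum_ja_jx_j\in(M\cap W)[v]$ run over one coset of $M_0$. Then each $a_j$ lies in a fixed coset of $\OF$. The coefficient of $x_j^*$ in $x$ is $a_j$ plus a linear combination of $a_{j+1},\dots,a_k$. Once these are fixed, $a_j$ is therefore confined to a box with half-sides $e^{v_i-w_{j,i}}$. By Lemma \ref{lem:poisson}, it takes at most $\exp(n(\bar v-\bar w_j-g)+O(n))$ values. Multiply these bounds and use \eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
If $\bar v<0$, then $h(2v)=0$. If $\bar v>g$, we replace $v$ by $v-(\bar v-g)$ and use Lemma \ref{lem:basic}(i). So assume that $0\le\bar v\le g$.

Put $M'=\fm M$, $f'=f_{M'}$ and $c=g^{-1/3}\le1/2$. Then $Q(M')\subseteq\fm\fn$ and $f'\le f\le f'+O(1+\kappa)$. By Lemma \ref{lem:poisson}, the ideal $\fm\fn$ contains a totally positive $\alpha_0$ with $|\alpha_0|_i\le2000e^{2g+\kappa}$ for all $i$. Write $\alpha_0=Q(x_0)$ with $x_0\in M$. Counting the points of $\OF x_0$ as in Lemma \ref{lem:basic}(ii), we see that $f'(u)\ge\bar u-O(g)$ for all $u$.

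Hence $f'(u)-c\bar u$ is bounded below on $\{u\ge v\}$. Choose $v'\ge v$ at which it is within $1$ of its infimum. Comparing with $u=v$, and using $f'(v)=O(g)$, we get
\begin{equation}\label{eq:vprime}
\overline{v'}=O(g)\quad\text{and}\quad f'(v')\le f(v)+O(cg).
\end{equation}
Moreover, $f'(v'+w)\ge f'(v')+c\bar w-1$ for all $w\ge0$.

For $x\in M'$, let $S(x)=\{i\mid |x|_i>e^{v'_i}\}$. We claim that there is a constant $A=A(m)\ge1$ such that, whenever $w\ge0$ and $\bar w=A/c$,
\begin{equation}\label{eq:claim}
\text{some }x\in M'[v'+w]\text{ satisfies }\sum_{i\in S(x)}w_i\ge n.
\end{equation}
Otherwise $M'[v'+w]$ is covered by at most $2^n$ sets $M'[v'+w\mathbf 1_S]$ with $\|w\mathbf 1_S\|<1$. Then $f'(v'+w)\le f'(v')+O(1)$ by Lemma \ref{lem:basic}(i), which is impossible for large $A$.

We now construct a totally positive $\alpha\in\fm\fn$ as a sum of values of $Q$ on $M'$. At each stage, put
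\[
a:=\bigl(\tfrac12\log|\alpha|_i\bigr)_i\quad\text{and}\quad b:=(v'-a)_+.
\]
Start with $\alpha=Q(x)$, where $x\ne0$ is given by \eqref{eq:claim} for the constant vector $w=A/c$. Since $a\le v'+A/c$ and $\bar a\ge0$, we have $\bar b\le\overline{v'}+A/c=O(g)$. As long as $\bar b>1$, apply \eqref{eq:claim} with $w=Ab/(c\bar b)$ and add $Q(x)$ to $\alpha$. The new vector $b$ vanishes on $S(x)$ and has not increased elsewhere. So $\bar b$ is multiplied by at most $1-c/A$.

The process stops after $J=O(c^{-1}\log g)$ steps. At that point, $a-v'$ is at most $\frac12\log J$ plus the sum of the $J$ vectors $w$ that were used. Thus
\begin{equation}\label{eq:a}
\|(v'-a)_+\|\le1\quad\text{and}\quad\|(a-v')_+\|=O(c^{-2}\log g).
\end{equation}
For each $\beta\in(\fm\fn)[2a-1]$, the element $\alpha+\beta$ of $\fm\fn$ is totally positive. It is therefore represented by a vector of $M$, which lies in $M[a+1]$. Hence $f_{\fm\fn}(2a-1)\le f(a+1)$. By Lemma \ref{lem:basic}, \eqref{eq:a} and \eqref{eq:vprime},
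\begin{align*}
h(2v)&\le h(2a-1)+O(1)\le f(a+1)+O(1+\kappa)\\
&\le f'(v')+O(\kappa+c^{-2}\log g)\le f(v)+O(\kappa+c^{-2}\log g+cg).\qedhere
\end{align*}
\end{proof}

\section{Gaussian measures on quadratic lattices}\label{sec:gauss}

Fix a subspace $W$ of $V$ of dimension $k$, and put $W_i=W\otimes_{\sigma_i}\R$. Then $\Gamma=M\cap W$ is a full lattice in the Euclidean space $W_1\perp\dots\perp W_n$, whose inner product we denote by $\langle\ ,\ \rangle$. For $v\in\R^n$, define
\[
q_v(x):=\pi\sum_ie^{-2v_i}|x|_i^2,\quad \Phi(v):=\log\sum_{x\in\Gamma}e^{-q_v(x)},\quad \mu_v(x):=e^{-q_v(x)-\Phi(v)}.
\]
So $\mu_v$ is a probability measure on $\Gamma$. For a subset $X$ of a Euclidean space, let $\mathcal N(X,s)$ be the least number of balls of radius $s$ that cover $X$.

\begin{prop}\label{prop:cover}
Fix $t>0$, $P\ge0$ and an integer $J\ge1$, and let $g$ be large in terms of $m,t,P,J$. Let $v\in\R^n$ and $1\le i\le n$, and put
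\[
\Delta:=\Phi(v+tg)-\Phi\bigl(v+tg-(t+P)g\,\be_i\bigr).
\]
Let $x_1,\dots,x_J$ be random vectors, where $x_l$ has law $\mu_{v^{(l)}}$ for some $v^{(l)}\le v$. Let $X$ be the image in $W_i$ of $\{\sum_la_lx_l\mid a_l\in\Z,\ |a_l|\le e^{tg}\}$. Then, with probability at least $1-1/g$,
\[
\log\mathcal N(X,e^{v_i-Pg})\le\Delta+O_{m,J}(\log g).
\]
\end{prop}

It is essential that the error term does not depend on $n$. We need two lemmas. The first is standard; see \cite{Ban} for (ii).

\begin{lem}\label{lem:theta}
For every $v\in\R^n$, we have
\begin{enumerate}
\item $\Phi(v)=nf_W(v)+O_m(n)$;
\item $\partial_i\Phi(v)=2\pi e^{-2v_i}\int|x|_i^2\,d\mu_v(x)$, and this number lies in $[0,k]$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Each point of $\Gamma[v]$ has weight at least $e^{-\pi n}$. For the upper bound, group the points $x$ according to the least $l\in\Z_{\ge0}^n$ with $x\in\Gamma[v+l]$. By Lemma \ref{lem:basic}(i),
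\[
e^{\Phi(v)}\le5^{mn}\,\#\Gamma[v]\Bigl(1+\sum_{j\ge1}\exp\bigl(mj-\pi e^{2j-2}\bigr)\Bigr)^n.
\]

(ii) The formula follows by differentiation. Let $\Gamma^*$ be the dual lattice. By Poisson summation, $\Phi(v)-k\sum_iv_i$ equals a constant plus $\log\sum_{\gamma\in\Gamma^*}e^{-q_{-v}(\gamma)}$, which is non-increasing in $v_i$.
\end{proof}

For a full lattice $\Lambda$ in a real vector space and a positive definite form $q$, put
\[
\Theta_{\Lambda,q}(\eta):=\sum_{\gamma\in\Lambda}e^{-q(\gamma+\eta)}\Big/\sum_{\gamma\in\Lambda}e^{-q(\gamma)}.
\]
By Poisson summation again, the characteristic function of $\mu_v$ is
\[
\varphi_v(\eta):=\int\cos(2\pi\langle\eta,x\rangle)\,d\mu_v(x)=\Theta_{\Gamma^*,q_{-v}}(\eta)>0.
\]

\begin{lem}\label{lem:domination}
Let $a_1=1,a_2,\dots,a_I$ be integers, and let $u,u^{(1)},\dots,u^{(I)}\in\R^n$ satisfy $\sum_la_l^2e^{2u_i^{(l)}}\le e^{2u_i}$ for all $i$. Then
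\[
\varphi_u(\eta)\le\prod_l\varphi_{u^{(l)}}(a_l\eta)\quad\text{for all }\eta.
\]
\end{lem}
\begin{proof}
Regev and Stephens-Davidowitz \cite{RS} showed that $\Theta_{\Lambda,q}(\eta)$ does not increase when a positive semidefinite form is added to $q$. We include the short argument. Let $\ell$ be a linear form. The derivative of $-\log\Theta_{\Lambda,q+s\ell^2}(\eta)$ at $s=0$ is a positive multiple of
\[
\sum_{y\in\Lambda+\eta,\ y'\in\Lambda}\bigl(\ell(y)^2-\ell(y')^2\bigr)e^{-q(y)-q(y')}
=\sum_{c\in\Lambda/2\Lambda}\Bigl(\sum_{z\in2\Lambda+c+\eta}\ell(z)e^{-q(z)/2}\Bigr)^2,
\]
where we changed variables to $y+y'$ and $y-y'$. This is non-negative, and the assertion follows.

Now take $\Lambda=(\Gamma^*)^I$, the orthogonal sum $q$ of the forms $q_{-u^{(l)}}$, and the point $(a_l\eta)_l$. The value of $\Theta$ is the right-hand side of the lemma. Add to $q$ the form $s\dist(\cdot,U)^2$, where $U$ is the subspace of all points $(a_lx)_l$, and let $s\to\infty$. Since $a_1=1$, we have $\Lambda\cap U=\{(a_l\gamma)_l\mid\gamma\in\Gamma^*\}$. So $\Theta$ decreases to $\Theta_{\Gamma^*,q'}(\eta)$, where $q'=\sum_la_l^2q_{-u^{(l)}}$. As $q'\le q_{-u}$, this limit is at least $\varphi_u(\eta)$.
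\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Put $s=e^{v_i-Pg}$, $G(x)=\exp(-\pi|x|_i^2/s^2)$ and $p=\int G\,d\mu_{v+tg}$. Then
\[
\log p=\Phi(v+tg-b\,\be_i)-\Phi(v+tg),\quad\text{where }e^{2b}=1+e^{2(t+P)g}.
\]
By Lemma \ref{lem:theta}(ii), we have $\log p=-\Delta+O_m(1)$ and $\Delta\le k(t+P)g$.

Let $K=\lceil g^3\rceil$, let $L$ be the largest power of $2$ with $JKL^2\le e^{2tg}$, and put $\mathcal A=\{1,2,4,\dots,L/2\}$. Let $d_1,\dots,d_J$ be independent, each being the difference of two independent uniform elements of $\{0,\dots,L-1\}$. For fixed $x_1,\dots,x_J$, the characteristic function of $\sum_ld_lx_l$ is
\[
\chi(\eta)=\prod_l\prod_{a\in\mathcal A}\cos^2(\pi a\langle\eta,x_l\rangle).
\]
Let $\mathcal E$ be the event, depending on $x_1,\dots,x_J$, that $\E_d\,G(\sum_ld_lx_l)<p/2$. We claim that $\Pr(\mathcal E)<1/g$.

Suppose not, and put $S(\eta)=\sum_l\sum_{a\in\mathcal A}\sin^2(\pi a\langle\eta,x_l\rangle)$. Apply Lemma \ref{lem:domination}, using each pair $(a,v^{(l)})$ exactly $K$ times. Since $\cos2\theta=1-2\sin^2\theta$, we obtain
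\begin{align*}
\varphi_{v+tg}(\eta)&\le\exp(-2K\,\E S(\eta))\le\exp\bigl(-2g^2\,\E[S(\eta)\mid\mathcal E]\bigr)\\
&\le\E\bigl[e^{-2g^2S(\eta)}\mid\mathcal E\bigr]\le\E[\chi(\eta)\mid\mathcal E]+J\,\#\mathcal A\,e^{-2g^2}.
\end{align*}
The third step is Jensen's inequality. The last uses $e^{-2g^2y}\le\min\{1,1-y+e^{-2g^2}\}$ for $0\le y\le1$. Integrate over $\eta\in W_i$ against the Gaussian probability measure whose characteristic function is $G$. This gives $p\le p/2+J\,\#\mathcal A\,e^{-2g^2}$, which is false for large $g$. The claim follows.

Suppose now that $\mathcal E$ does not occur. Each value of $(d_l)_l$ has probability at most $L^{-J}$, and $e^{-\pi g^2}\le p/4$. So the set
\[
\mathcal D=\Bigl\{d\in\Z^J\ \Big|\ |d_l|<L\text{ for all }l,\ \bigl|\textstyle\sum_ld_lx_l\bigr|_i\le gs\Bigr\}
\]
has at least $pL^J/4$ elements. Take a maximal set of points of $X$ at mutual distances greater than $2gs$, and a coefficient vector $a$ for each of them. The translates $a+\mathcal D$ are disjoint and lie in $[-2e^{tg},2e^{tg}]^J$. So there are at most $4(5e^{tg}/L)^J/p=g^{O(J)}/p$ such points. The balls of radius $2gs$ around them cover $X$, and each is covered by $g^{O(m)}$ balls of radius $s$.
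\end{proof}

\section{Progressions with small covering numbers}\label{sec:prog}

In this section, $T$ tends to infinity along a sequence of real numbers, and all vectors may depend on $T$. We write $A\lesssim A'$ if $A\le T^{o(1)}A'$. The following elementary statement is in the spirit of Hochman's inverse theorem for entropy \cite{Hoc}.

\begin{prop}\label{prop:progression}
Fix integers $1\le r\le k$ and $Z\ge0$. For $0\le z\le Z$ and $1\le j\le k$, let $y_{z,j}\in\R^k$ satisfy
\begin{equation}\label{eq:frames}
|y_{z,j}|\lesssim T^{-z}\quad\text{and}\quad|y_{z,1}\wedge\dots\wedge y_{z,r}|\gtrsim T^{-rz}.
\end{equation}
Let $X$ be the set of integer combinations of all the $y_{z,j}$ with coefficients of absolute value at most $T^2$.
\begin{enumerate}
\item We have $\mathcal N(X,T^{-Z})\gtrsim T^{r(Z+2)}$.
\item If $r<k$ and $\mathcal N(X,T^{-Z})\lesssim T^{r(Z+2)}$, then $|y_{0,1}\wedge\dots\wedge y_{0,k}|\lesssim T^{-Z}$.
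\end{enumerate}
\end{prop}
\begin{proof}
Put $y_{-1,j}=\lfloor T\rfloor y_{0,j}$, and let $Y_z$ be the span of $y_{z,1},\dots,y_{z,r}$. By \eqref{eq:frames}, uniformly for $a\in\R^r$,
\begin{equation}\label{eq:conditioned}
\Bigl|\sum_{j\le r}a_jy_{z,j}\Bigr|=T^{-z+o(1)}|a|.
\end{equation}

(i) Fix a small $\epsilon>0$. For $-1\le z\le Z$, let $A_z$ consist of the sums $\sum_{j\le r}a_jy_{z,j}$ with $a_j\in\lceil T^\epsilon\rceil\Z$ and $|a_j|\le T^{1-\epsilon}$. For large $T$, the set $A_z$ is $T^{-z}$-separated, has at least $T^{r(1-2\epsilon)}$ points, and lies in the ball of radius $T^{1-z}/10$ about $0$.

Consider two different choices of summands in $A_{-1}+\dots+A_Z\subseteq X$. Looking at the first index at which they differ, we see that the sums are at distance at least $T^{-Z}/2$. Hence $\mathcal N(X,T^{-Z})\gg T^{r(Z+2)(1-2\epsilon)}$. As $\epsilon$ is arbitrary, (i) follows.

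(ii) We may assume that $Z\ge1$. Call $x$ \emph{short} if it is an integer combination of the $y_{z,j}$, $z\ge0$, with coefficients $\lesssim T$. We claim that for $1\le l\le Z$,
\begin{equation}\label{eq:stuck}
x\text{ short and }|x|\lesssim T^{1-l}\ \Longrightarrow\ \dist(x,Y_l)\le T^{-l}\text{ for large }T.
\end{equation}
Suppose that this fails along a subsequence. Let $A'$ consist of the vectors $\sum_{j\le r}a_jy_{l,j}+bx$ with $a_j\in\lceil T^\epsilon\rceil\Z$, $|a_j|\le T^{2-\epsilon}$, $b\in\Z$ and $|b|\le T^{1-\epsilon}$. This set is $T^{-l}$-separated, has at least $T^{(2r+1)(1-2\epsilon)}$ points, and lies in the ball of radius $T^{2-l}/10$. Use $A'$ in place of $A_{l-1}+A_l$ in the proof of (i). The sum still lies in $X$, and we get $\mathcal N(X,T^{-Z})\gtrsim T^{r(Z+2)+1}$, contrary to the hypothesis.

Let $1\le z\le Z$ and $x=y_{z-1,j}$ with $1\le j\le k$. By \eqref{eq:stuck} and \eqref{eq:conditioned}, we can subtract from $x$ an integer combination $u_z$ of $y_{z,1},\dots,y_{z,r}$, with coefficients $\lesssim T$, so that the remainder has length $\lesssim T^{-z}$. The remainder is short, so we can repeat this step. In the end,
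\[
|x-u_z-\dots-u_Z|\lesssim T^{-Z},\quad\text{where }u_l\in Y_l\text{ and }|u_l|\lesssim T^{1-l}.
\]
Let $\theta_l$ be the largest distance from a unit vector of $Y_{l-1}$ to $Y_l$. As the two spaces have the same dimension, $\theta_l$ is the operator norm of the difference of their orthogonal projections. So $\dist(u_l,Y_z)\le|u_l|(\theta_{z+1}+\dots+\theta_l)$, and hence
\begin{equation}\label{eq:dist}
\dist(y_{z-1,j},Y_z)\lesssim T^{-Z}+\sum_{z<l\le Z}T^{1-l}\theta_l.
\end{equation}
Taking $j\le r$ and using \eqref{eq:conditioned}, we see that $T^{1-z}\theta_z$ satisfies the same bound. By descending induction, $T^{1-z}\theta_z\lesssim T^{-Z}$ for all $z$. Now \eqref{eq:dist} with $z=1$ shows that every $y_{0,j}$ is at distance $\lesssim T^{-Z}$ from the proper subspace $Y_1$. Since $|y_{0,j}|\lesssim1$, this proves (ii).
\end{proof}

\section{Proof of Main Results}\label{sec:proof}

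Theorem \ref{thm:ideal} says that $g=O_m(1+\kappa)$ once $n$ is large in terms of $m$. Suppose that it is false for some $m$. Then there is a sequence of triples $(F,M,\fm)$, with $M$ of rank $m$ representing all totally positive elements of $\fm\fn$, along which
\[
n\to\infty,\qquad g\to\infty,\qquad\kappa/g\to0.
\]
We keep this assumption until the end of the proof of Theorem \ref{thm:ideal}. Limits refer to this sequence, and we pass to subsequences freely. Each $o(1)$ is bounded by a non-random null sequence. An event is \emph{likely} if its probability tends to $1$.

\medskip
\noindent\textbf{The random box.}

Let $\xi$ be a standard Gaussian vector in $\R^n$, so that $\bar\xi$ has variance $1/n$. For $R\ge1$ and $d\in\R$, define
\[
H_R(d):=g^{-1}\sup_{\bar u=dg}\E\,h(u+Rg\xi).
\]

\begin{lem}\label{lem:centre}
Along a subsequence, there are a constant $\tau\in[0,1]$, numbers $R\to\infty$ and $\varepsilon>0$, and vectors $v^0\in\R^n$ with the following properties.
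\begin{enumerate}
\item The number $\omega:=H_R(\tau)+R/\sqrt n+(\kappa+g^{2/3}\log g)/g$ satisfies $\omega\to0$ and $\omega/\varepsilon\to0$.
\item We have $\overline{v^0}=(\tau/2+o(1))g$ and $\E f(v^0+Rg\xi)>\varepsilon g$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:basic}, the function $H_R$ is non-decreasing, and
\begin{gather}
H_R(d+s)\le H_R(d)+s_++O(1/g),\label{eq:Hlip}\\
(d-1)_+\le H_R(d)\le d_++O(1/g+R/\sqrt n).\notag
\end{gather}
Also, $2\xi$ has the law of $\xi+\sqrt3\,\xi'$, where $\xi'$ is an independent copy of $\xi$. Conditioning on $\xi'$ and using \eqref{eq:Hlip}, we get
\[
H_{2R}(d)\le H_R(d)+O(1/g+R/\sqrt n).
\]

Pass to a subsequence along which $H_R$ converges pointwise for each fixed $R\in\{1,2,4,\dots\}$. As $R$ grows, the limits decrease to a non-decreasing $1$-Lipschitz function $H$ with $(d-1)_+\le H(d)\le d_+$. By a diagonal argument, we can let $R$ tend to infinity so slowly that $R/\sqrt n\to0$ and that both $H_R$ and $H_{2R}$ tend to $H$ pointwise. Put $\tau=\max\{d\mid H(d)=0\}$. Then $0\le\tau\le1$ and $\omega\to0$.

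For each fixed $s>0$, the number $H_{2R}(\tau+s)$ has a positive limit. So we can let $s\to0$ so slowly that $\varepsilon:=H_{2R}(\tau+s)/3$ satisfies $\omega/\varepsilon\to0$. Choose $v^0$ with mean $(\tau+s)g/2$ and $\E\,h(2v^0+2Rg\xi)\ge2\varepsilon g$. Proposition \ref{prop:lower} gives
\[
\E f(v^0+Rg\xi)\ge2\varepsilon g-O(\omega g)>\varepsilon g.\qedhere
\]
\end{proof}

From now on, $v:=v^0+Rg\xi$. We use two standard properties of this random vector. First, the Gaussian Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
\operatorname{Var}\psi(v)\le R^2g^2/n\quad\text{if $\psi$ is $1$-Lipschitz for $\|\cdot\|$}.
\end{equation}
Second, for every $i$ and every real $b$,
\begin{equation}\label{eq:tv}
\text{$v$ and $v-b\,\be_i$ are at total variation distance at most }|b|/(Rg).
\end{equation}

\medskip
\noindent\textbf{The subspace spanned by short vectors.}

\begin{lem}\label{lem:subspace}
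Along a subsequence, there are a constant $k\in\{1,\dots,m\}$ and non-random subspaces $W\subseteq V$ of dimension $k$ such that, with $\lambda:=10^{-k}\varepsilon g$, the following event is likely:
\[
f_W(v)\ge f_{W'}(v)+7\lambda\quad\text{for all proper subspaces $W'$ of $W$}.
\]
\end{lem}
\begin{proof}
Put $f^{(k)}(u)=\max_{\dim W\le k}f_W(u)$, so that $f^{(0)}=0$ and $f^{(m)}=f$. By Lemma \ref{lem:basic}(i), $f^{(k)}$ is within $O(1)$ of the $m$-Lipschitz function $u\mapsto\inf_{u'}(f^{(k)}(u')+m\|u-u'\|)$. By \eqref{eq:poincare}, the standard deviation of $f^{(k)}(v)$ is therefore $O(\omega g)=o(\varepsilon g)$.

Let $k$ be the least index with $\E(f-f^{(k)})(v)\le10^{-k}\varepsilon g$. Then $k\ge1$ by Lemma \ref{lem:centre}(ii), and we may assume that $k$ is constant. Note that $\lambda\to\infty$ and $\omega g=o(\lambda)$. For each subspace $W$ of dimension $k$, put
\[
A_W:=\{u\in\R^n\mid f(u)-f_W(u)\le2\lambda,\ \ f(u)-f^{(k-1)}(u)\ge9\lambda\}.
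\]
By Chebyshev's inequality, it is likely that $v$ lies in some $A_W$.

Let $u\in A_W$ and $u'\in A_{W'}$ with $W\ne W'$. By Lemma \ref{lem:basic}(i) and (iv),
\[
9\lambda\le f(u)-f_{W\cap W'}(u)\le4\lambda+2m\|u-u'\|+O(1).
\]
So $\|u-u'\|\ge\lambda/m$. In particular, the countably many sets $A_W$ are disjoint, and the numbers $a_W:=\Pr(v\in A_W)$ have sum $1-o(1)$.

Divide the sets $A_W$ into two classes, with unions $A$ and $A'$. Applying \eqref{eq:poincare} to the distance from $A$, we get
\[
\Pr(v\in A)\Pr(v\in A')\le\frac{m^2R^2g^2}{n\lambda^2}=o(1).
\]
Averaging over a random division gives $\sum_{W\ne W'}a_Wa_{W'}=o(1)$. Hence $\max_Wa_W\ge\sum_Wa_W^2=1-o(1)$. A subspace attaining the maximum has the required property.
\end{proof}

We apply Section \ref{sec:gauss} to this subspace $W$. Given $v$, let $x_1,\dots,x_k$ be independent with law $\mu_v$. When they form a basis of $W$, define $w_j$ as in Proposition \ref{prop:upper}, and put
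\[
p_j:=(v-w_j)/g\in\R^n.
\]
On the event in Lemma \ref{lem:subspace}, every proper subspace of $W$ has $\mu_v$-measure at most $e^{-7n\lambda+O(n)}=o(1)$, by Lemma \ref{lem:theta}(i). Moreover, $|x_j^*|_i\le|x_j|_i$, and $\E(\log|x_j|_i-v_i)_+=O(1)$ by Lemma \ref{lem:theta}(ii). Hence there is a likely event $\mathcal B$ on which $x_1,\dots,x_k$ is a basis of $W$ and
\begin{equation}\label{eq:B}
\bar v=(\tau/2+o(1))g,\qquad\|(-p_j)_+\|=o(1)\quad(1\le j\le k).
\end{equation}
By Proposition \ref{prop:upper}(i), on $\mathcal B$ we have
\begin{equation}\label{eq:sum}
\sum_j\bar p_j\le k/2+o(1).
\end{equation}

Fix any outcome in $\mathcal B$, and regard its vectors $w_j$ and numbers $\bar p_j$ as non-random. Apply Proposition \ref{prop:upper}(ii) with this basis to a fresh copy of $v$. The centre $v^0+tg+w_j$ has mean $(\tau+t-\bar p_j+o(1))g$. Since $H_R$ is a supremum over all centres, \eqref{eq:Hlip} gives, for every $t\ge0$,
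\begin{equation}\label{eq:key}
g^{-1}\E f_W(v+tg)\le\sum_j\bigl(t-\bar p_j+o(1)\bigr)_++O(\omega).
\end{equation}
For $t=0$, the left-hand side is at least $6\lambda/g$ by Lemma \ref{lem:subspace}, while $\omega=o(\lambda/g)$. So at least one term of the sum is positive. Together with \eqref{eq:B}, this shows that $\min_j\bar p_j=o(1)$ on $\mathcal B$.

Let $p^{(1)}\le\dots\le p^{(k)}$ be the numbers $\bar p_j$ in increasing order. Let $r$ be the largest index for which $p^{(r)}\to0$ in probability. We have just seen that $r\ge1$.

\medskip
\noindent\textbf{Growth of the theta function.}

Let $i$ be uniformly distributed in $\{1,\dots,n\}$, independently of $v,x_1,\dots,x_k$. Put $\Psi(t):=(ng)^{-1}\E\,\Phi(v+tg)\ge0$. By Lemma \ref{lem:theta},
\begin{equation}\label{eq:Psi}
\Psi(t)=g^{-1}\E f_W(v+tg)+o(1),\qquad\Psi'(t)=\E\,\partial_i\Phi(v+tg)\in[0,k].
\end{equation}

\begin{lem}\label{lem:slope}
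Fix $t>0$.
\begin{enumerate}
\item We have $\liminf\Psi'(t)\ge r$.
\item If $r<k$, then $\liminf\Psi'(t)>r$.
\end{enumerate}
\end{lem}
\begin{proof}
By the definition of $r$ and \eqref{eq:B}, it is likely that $\|p_j\|=o(1)$ for $r$ indices $j$. By Markov's inequality, it is then likely that $p_{j,i}=o(1)$ for these indices. The norm in $\bigwedge^rW_i$ of the exterior product of the corresponding $x_j$ is at least the product of their lengths $|x_j^*|_i$. Using also Lemma \ref{lem:theta}(ii), we see that the following event is likely:
\begin{equation}\label{eq:good}
\begin{gathered}
|x_j|_i\le ge^{v_i}\text{ for all }j,\text{ and}\\
|x_{j_1}\wedge\dots\wedge x_{j_r}|_i\ge e^{rv_i-o(g)}\text{ for some }j_1,\dots,j_r.
\end{gathered}
\end{equation}

Fix an integer $Z$ such that $P:=Zt/2>k$, and put $T=e^{tg/2}$. Let $x_{0,j}=x_j$. Given $v$ and $i$, take for each $1\le z\le Z$ independent vectors $x_{z,1},\dots,x_{z,k}$ with law $\mu_{v-(z\log T)\be_i}$. Since $R\to\infty$, it follows from \eqref{eq:tv} that \eqref{eq:good} is also likely for these vectors, with $v_i-z\log T$ in place of $v_i$. So, on a likely event, the vectors $y_{z,j}=e^{-v_i}x_{z,j}\in W_i$ satisfy \eqref{eq:frames}, after reordering them for each $z$. Proposition \ref{prop:progression} applies to every sequence of outcomes in these events. Let $X$ be the progression defined there.

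Let $\Delta\ge0$ be as in Proposition \ref{prop:cover}. By \eqref{eq:tv} and Lemma \ref{lem:theta}(ii),
\begin{equation}\label{eq:mean}
\E\Delta=\int_0^{(t+P)g}\E\,\partial_i\Phi(v+tg-b\,\be_i)\,db=(t+P)g\bigl(\Psi'(t)+o(1)\bigr).
\end{equation}
Note that $T^2=e^{tg}$, $T^Z=e^{Pg}$ and $(Z+2)\log T=(t+P)g$. Apply Proposition \ref{prop:progression}(i), and Proposition \ref{prop:cover} conditionally on $v$ and $i$, with $J=k(Z+1)$. We find that it is likely that
\begin{equation}\label{eq:sandwich}
r(t+P)g-o(g)\le\log\mathcal N(X,T^{-Z})\le\Delta+o(g).
\end{equation}
Together with \eqref{eq:mean}, this proves (i).

For (ii), suppose that $r<k$ and that $\Psi'(t)\to r$ along a subsequence. The non-negative random variable $\Delta/g$ then has mean $r(t+P)+o(1)$, and it is likely to be at least $r(t+P)-o(1)$. So it tends to $r(t+P)$ in probability. By \eqref{eq:sandwich} and Proposition \ref{prop:progression}(ii), it is likely that
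\[
\exp\Bigl(-g\sum_jp_{j,i}\Bigr)=|y_{0,1}\wedge\dots\wedge y_{0,k}|\le e^{-Pg+o(g)}.
\]
Hence there is an outcome in $\mathcal B$ for which $\sum_jp_{j,i}\ge P-o(1)$ for all but $o(n)$ indices $i$. By \eqref{eq:B}, this outcome satisfies $\sum_j\bar p_j\ge P-o(1)$. As $P>k$, this contradicts \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ideal}]
We derive a contradiction for each value of $r$.

\textbf{Case I: $r<k$.} By the maximality of $r$ and \eqref{eq:B}, there is a constant $t_0>0$ such that, along a subsequence, some outcome in $\mathcal B$ has $p^{(r+1)}\ge t_0$. Use this outcome in \eqref{eq:key}. By \eqref{eq:Psi}, we get $\Psi(t_0)\le rt_0+o(1)$. On the other hand, Fatou's lemma and Lemma \ref{lem:slope}(ii) give
\[
\liminf\Psi(t_0)\ge\int_0^{t_0}\liminf\Psi'(t)\,dt>rt_0.
\]

\textbf{Case II: $r=k$.} Fatou's lemma and Lemma \ref{lem:slope}(i) give $\liminf\Psi(3)\ge3k$. Fix an outcome in $\mathcal B$. Its basis satisfies $\bar w_j\le\overline{v^0}+o(g)$ for all $j$. So Proposition \ref{prop:upper}(iii) applies at every point whose mean is at least $\overline{v^0}+3g$. Since $f_W$ is non-decreasing, we have for every $u\in\R^n$
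\[
f_W(u+3g)\le k\bigl(\max\{\bar u,\overline{v^0}\}+2g\bigr)+O(1).
\]
Take $u=v$ and average. This gives $\Psi(3)\le k(\tau/2+2)+o(1)\le5k/2+o(1)$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
A universal lattice $M$ has $\fn(M)=\OF$. So Theorem \ref{thm:ideal} applies with $\fm=\OF$, and gives $\rd(F)\le2^{C_0(m)}$ whenever $n\ge C_0(m)$.
\end{proof}

For regular lattices, we use the following result of Kala and Park.

\begin{thm}[{\cite[Theorem 1.1]{KP}}]\label{thm:KP}
Let $M$ be a positive definite regular $\OF$-lattice of rank at least $4$ with $\mathfrak s(M)\subseteq\OF$. Then $M$ has a sublattice $M'$ of the same rank whose non-zero values are exactly the totally positive elements of $2\mathfrak s(M')$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $M$ be regular of rank $m\ge4$. Scaling $Q$ by $2$ preserves regularity, so we may assume that $\mathfrak s(M)\subseteq\OF$. Take $M'$ as in Theorem \ref{thm:KP}. Since $2\fn(M')\subseteq2\mathfrak s(M')$, Theorem \ref{thm:ideal} applies to $M'$ with $\fm=2\OF$. Hence $\rd(F)\le4^{C_0(m)}$ whenever $n\ge C_0(m)$.
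\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Leshin \cite{Les} proved that $F_0$ has only finitely many solvable extensions of derived length at most $\ell$ with root discriminant below a given bound. By Theorem \ref{thm:regular}, only finitely many of the fields in (i) therefore have degree greater than $C(m)$. This proves (i). Assertion (ii) follows, because the degree of $\Q(\zeta_k+\zeta_k^{-1})$ tends to infinity with $k$.
\end{proof}

\end{document}
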